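\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
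\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Int}{Int}

\title{The $p$-curvature conjecture for flat connections of Shimura type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Grothendieck's $p$-curvature conjecture for every flat connection, on any smooth complex variety, whose adjoint monodromy is pulled back from a Shimura variety. The Shimura variety need not be of abelian type. As a consequence, the conjectures of Grothendieck and Katz hold for all flat connections on all locally symmetric varieties of higher rank. This removes the isotropy hypothesis from a theorem of Farb and Kisin.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a smooth connected complex variety, and let $M=(M,\nabla)$ be a vector bundle on $Y$ with a flat connection. The pair $(Y,M)$ descends to a finitely generated subring $R\subset\CC$. Its reduction at a closed point of $\Spec R$, of residue characteristic $p$, has a $p$-curvature
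\[
\psi(\partial)=\nabla_{\partial}^{\,p}-\nabla_{\partial^p},
\]
which is the obstruction to the existence of a basis of horizontal sections. We say that $M$ has \emph{vanishing $p$-curvatures} if $\psi=0$ at all closed points of some dense open subset of $\Spec R$. Two conjectures relate the $p$-curvatures to the monodromy:
\begin{enumerate}
\item (Grothendieck) If $M$ has vanishing $p$-curvatures, then $M$ becomes trivial on a finite \'etale cover of $Y$.
\item (Katz, \cite{Ka82}) The Lie algebra of the generic differential Galois group of $M$ is the smallest algebraic Lie subalgebra of $\End(M)\otimes\CC(Y)$ whose reductions contain almost all of the $p$-curvatures.
\end{enumerate}
Katz proved (1) for Gauss--Manin connections and certain of their direct factors (\cite{Ka72}). Work of the Chudnovskys, Andr\'e and Bost settles the case of solvable monodromy (\cite{CC85}, \cite{An04}, \cite{Bos01}). Andr\'e also treats all subquotients of tensor constructions on a Gauss--Manin connection, provided that some fiber has connected motivic Galois group (\cite[\S 16]{An04}). This proviso holds for abelian schemes, so his theorem covers connections pulled back from Shimura varieties of abelian type. Farb and Kisin proved (1) and (2) for \emph{every} connection on a locally symmetric variety, when each $\QQ$-simple factor of the group has real rank at least $2$ and $\QQ$-rank at least $1$ (\cite[Theorem 3]{FK09}). Their proof uses unipotent monodromy at the boundary. They give a second proof, through Andr\'e's theorem, which needs a family of abelian varieties.

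A compact Shimura variety of type $E_6$ or $E_7$ has no boundary, and its local systems are not known to come from geometry. In this note we prove the conjectures for such varieties too, and we prove (1) for connections pulled back along an arbitrary map to an arbitrary Shimura variety.

The hypothesis can be stated in terms of monodromy alone. Let $H$ be the Zariski closure of the monodromy group of $M$, and let $\mf{h}^{\mr{ss}}$ be the quotient of $\Lie H$ by its solvable radical. The adjoint action makes $\mf{h}^{\mr{ss}}$ a local system on $Y$. We say that $M$ is \emph{of Shimura type} if, on some connected finite \'etale cover of $Y$, this local system is a direct summand of $\WW\otimes\CC$ for a polarizable variation of $\ZZ$-Hodge structure $\WW$ with Hodge types in
\[
\{(-1,1),\ (0,0),\ (1,-1)\}.
\]
For example, let $(G,X)$ be any Shimura datum and $Y\to\Gamma\backslash X^+$ any morphism to an associated connected Shimura variety of neat level. Every connection whose monodromy is the composite of $\pi_1(Y)\to\Gamma$ with an algebraic representation of $G_{\CC}$ is of Shimura type: one takes for $\WW$ the pullback of the variation attached to $\Lie G$.

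\begin{thm}\label{mainthm}
Let $Y$ be a smooth connected complex variety, and let $M$ be a flat connection of Shimura type on $Y$. If $M$ has vanishing $p$-curvatures, then $M$ becomes trivial on a finite \'etale cover of $Y$.
\end{thm}

The cases that do not follow from Andr\'e's theorem are those involving Shimura data not of abelian type: $E_6$, $E_7$, and the trialitarian and mixed data of type $D$. Together with Margulis superrigidity, Theorem \ref{mainthm} gives:

\begin{cor}\label{maincor}
Let $(G,X)$ be a Shimura datum with $G$ adjoint, and suppose that every $\QQ$-simple factor of $G$ has real rank at least $2$. Let $\Gamma\subset G(\QQ)^+$ be a torsion-free arithmetic subgroup, and let $S=\Gamma\backslash X^+$. Then Conjectures (1) and (2) hold for every flat connection on $S$.

More generally, they hold for every flat connection on a smooth connected variety $Y$ with a morphism $Y\to S$ such that $\pi_1(Y)\to\Gamma$ has virtually solvable kernel and image of finite index.
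\end{cor}

The second assertion applies, for instance, to abelian schemes over $S$ and to general linear sections of $S$ of dimension at least $2$.

Both results come from a reciprocity law (Theorem \ref{reciprocity}). Suppose that $G$ is adjoint and $\QQ$-simple. Then the adjoint connection is a sum of irreducible connections $\mc{V}_\sigma$, indexed by the embeddings $\sigma$ of a totally real field. Pull these back to a projective curve over a number field, with Zariski-dense monodromy. We show that for almost all places $v$, the $p$-curvature of $\mc{V}_\sigma$ at $v$ vanishes exactly when the group is compact at the real place $\Fr_v^{-1}\circ\sigma$.

Here is how the proof relates to earlier work. The passage from $p$-curvature to the Kodaira--Spencer map, and from there to unitarity, is due to Katz (\cite{Ka72}). Esnault and Groechenig carried it out for rigid connections on projective varieties (\cite{EG20}). To get finite monodromy one needs unitarity of all Galois conjugates of the local system, and so one must know how the crystalline Frobenius permutes these conjugates. This is also the strategy of \cite{EG26}, where the permutation is determined for ``privileged'' local systems, whose coefficient fields are cyclotomic. In our setting the coefficient field can be any totally real field. We read off the permutation from two theorems, which we use without reproving them: the comparison of the $p$-adic and complex Riemann--Hilbert correspondences on Shimura varieties, by Diao--Lan--Liu--Zhu (\cite{DLLZ}), and the crystallinity of the canonical $p$-adic local systems, due in non-abelian type to Esnault--Groechenig and Pila--Shankar--Tsimerman (\cite{PST}).

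The note is organized as follows. In \S\ref{recsection} we recall the standard facts about $p$-curvature. The comparison of \cite{DLLZ} is a statement in characteristic zero, whereas $p$-curvature depends on an integral model. In \S\ref{frobsection} we bridge this gap on a projective curve, by showing that stability forces an isomorphism of isocrystals to respect the relevant lattices. In \S\ref{SVsection} we prove the reciprocity law, reduce Theorem \ref{mainthm} to it, and deduce Corollary \ref{maincor}.

We do not prove the conjecture for arbitrary summands of Gauss--Manin connections, nor for arbitrary rigid connections. Both questions remain open (see the introduction to \cite{EG26}). Frobenius structures are available in those settings, but the matching of their eigenspaces with Betti conjugates is not; it would follow from \cite[Conjecture 1.4]{DLLZ}. The rank hypothesis in Corollary \ref{maincor} is also a real restriction, since the case of all connections on Shimura curves contains the whole of Grothendieck's conjecture (\cite[\S 1]{FK09}). Theorem \ref{mainthm} has no rank hypothesis.

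\section{Recollection on \texorpdfstring{$p$}{p}-curvature}\label{recsection}

Throughout, $\pi_1$ denotes the topological fundamental group, and number fields are subfields of $\CC$. The property of having vanishing $p$-curvatures does not depend on the ring $R$ or on the model over it (\cite[\S IV]{Ka82}). It is preserved by pullback, direct sums, tensor products, duals and subquotients. If $(Y,M)$ is defined over a number field, it means that $\psi=0$ at all but finitely many places. We will use three deeper facts.

\begin{thm}[Theorem 13.0 of \cite{Ka70}]\label{katzlocal}
A connection with vanishing $p$-curvatures has regular singularities, and its local monodromy at infinity has finite order.
\end{thm}

\begin{thm}[\cite{An04}; see also \cite{CC85} and Theorem 2.9 of \cite{Bos01}]\label{solvable}
A connection with vanishing $p$-curvatures and solvable monodromy group becomes trivial on a finite \'etale cover.
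\end{thm}

\begin{thm}[Theorem 10.2 of \cite{Ka82}; see \S 1 of \cite{FK09}]\label{katzequiv}
If Conjecture (1) holds for all flat connections on $Y$, then so does Conjecture (2).
\end{thm}

We also use Cartier descent (\cite[Theorem 5.1]{Ka70}). Let $Z$ be a smooth variety over a perfect field of characteristic $p$, with absolute Frobenius $F$. Then $J\mapsto(F^*J,\nabla^{\mr{can}})$ is an equivalence from coherent sheaves on $Z$ to coherent sheaves with a flat connection of $p$-curvature zero. In particular, every horizontal coherent subsheaf of $F^*J$ is the pullback of a subsheaf of $J$.

Consider a vector bundle of degree zero on a smooth projective curve, equipped with either a connection or a Higgs field. We call it \emph{stable} if every non-zero proper coherent subsheaf that is invariant under the connection, or the Higgs field, has negative degree.

\begin{lem}\label{open}
Let $k$ be a number field, and let $\mc{C}$ be a smooth projective curve over $\mc{O}_k[1/n]$ with geometrically connected fibers. Let $M$ be a vector bundle of degree zero on $\mc{C}$ with a connection or a Higgs field. If $M_{\CC}$ is stable, then so is the reduction of $M$ at all but finitely many places.
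\end{lem}

\begin{proof}
Embed $M$ as a subbundle of $\mc{O}(m)^{\oplus r}$. This bounds from above the degrees of subsheaves of all fibers of $M$. The non-zero proper subsheaves of non-negative degree are therefore parametrized by a finite union $Q$ of Quot schemes, which is proper over $\mc{O}_k[1/n]$. Let $I\subset M_Q$ be the universal subsheaf. In both cases the composite
\[
I\to M_Q\otimes\Omega^1\to (M_Q/I)\otimes\Omega^1
\]
is $\mc{O}$-linear. Its target is flat over $Q$, so it vanishes on the fibers over a closed subset of $Q$. The image of this subset in $\Spec\mc{O}_k[1/n]$ is closed, and by hypothesis it omits the generic point.
\end{proof}

\section{Frobenius pullback}\label{frobsection}

In this section $\kappa$ is a finite field of odd characteristic $p$, and $\mc{C}$ is a smooth projective curve over $W(\kappa)$ with geometrically connected fibers. Let $\mf{C}$ be its $p$-adic completion, and let $F$ be the absolute Frobenius of its special fiber. A bar denotes reduction modulo $p$.

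Let $N$ be a vector bundle with connection on $\mf{C}$, with a filtration by subbundles
\[
N=\Fil^0\supset\Fil^1\supset\Fil^2\supset\Fil^3=0
\]
such that $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega^1$. We set $\Fil^i=N$ for $i<0$. Let $E=\bigoplus E^i$ be the associated graded bundle, and let $\theta\colon E^i\to E^{i-1}\otimes\Omega^1$ be the Higgs field induced by $\nabla$.

We recall the definition of $F^*N$. Let $\Spf A\subset\mf{C}$ be an affine open with an \'etale coordinate $t$, and put $\partial=d/dt$. For two lifts $\phi,\phi'$ of Frobenius to $A$, the Taylor series
\begin{equation}\label{taylor}
\phi^*e\longmapsto\sum_{j\geq0}\frac{(\phi(t)-\phi'(t))^j}{j!}\,\phi'^*(\nabla_\partial^je)
\end{equation}
converges, because $p$ is odd. It defines a horizontal isomorphism $\phi^*N\to\phi'^*N$, and these isomorphisms glue the local pullbacks to a connection $F^*N$ on $\mf{C}$. If $N[1/p]$ is the connection underlying a convergent isocrystal, then $(F^*N)[1/p]$ underlies the Frobenius pullback of that isocrystal.

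The lattice in the next lemma is the one used by Faltings in \cite[\S II]{Fa89}. Its reduction is the inverse Cartier transform of Ogus--Vologodsky (\cite{OV07}, \cite{LSZ15}), and the formula for its $p$-curvature goes back to \cite{Ka72}. We include the short proof.

\begin{lem}\label{lattice}
The submodules $\sum_{i=0}^2p^{-i}\phi^*\Fil^i\subset(\phi^*N)[1/p]$ glue to a locally free, $\nabla$-stable lattice $\wt{N}\subset(F^*N)[1/p]$. The connection $\wt{N}/p$ has a filtration by horizontal subbundles
\[
0=U_{-1}\subset U_0\subset U_1\subset U_2=\wt{N}/p
\]
with the following properties.
\begin{enumerate}
\item There are horizontal isomorphisms $U_i/U_{i-1}\cong(F^*\ol{E}{}^i,\nabla^{\mr{can}})$.
\item The $p$-curvature of $\wt{N}/p$ carries $U_i$ into $U_{i-1}$ and induces $-F^*\ol{\theta}$ on the graded pieces. It vanishes if and only if $\ol{\theta}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
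Locally, define $U_i$ to be the image modulo $p$ of $\sum_{m=0}^{i}p^{-m}\phi^*\Fil^m$. Let $e\in\Fil^i$ with $0\leq i\leq2$, and apply \eqref{taylor} to $p^{-i}\phi^*e$. The $j$-th term lies in
\[
\frac{p^{\,j-i}}{j!}\,\phi'^*\Fil^{i-j}.
\]
If $j\leq i$, then $j!$ is a unit, and the term lies in $p^{-(i-j)}\phi'^*\Fil^{i-j}$. If $j>i$, then $p^{j-i}/j!\in\ZZ_p$. This is clear for $j\leq2$, and for $j\geq3$ it follows from $v_p(j!)\leq(j-1)/2\leq j-2$. So the term lies in $\phi'^*N$, and when $i=0$ it even lies in $p\,\phi'^*N$. It follows that $\wt{N}$ and the $U_i$ do not depend on $\phi$. Moreover the terms with $j\geq1$ reduce into $U_{i-1}$, so the map
\begin{equation}\label{graded}
F^*\ol{E}{}^i\to U_i/U_{i-1},\qquad F^*\ol{e}\mapsto p^{-i}\phi^*e,
\end{equation}
does not depend on $\phi$ either.

The remaining assertions are local. Take the lift with $\phi(t)=t^p$. Choose a basis $(e_a)$ of $N$ and integers $i_a$ such that $\Fil^i$ is spanned by the $e_a$ with $i_a\geq i$. Then the elements $\tilde e_a=p^{-i_a}\phi^*e_a$ form a basis of $\wt{N}$, and $U_i$ is spanned by those with $i_a\leq i$. Hence \eqref{graded} is an isomorphism.

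Write $\nabla_\partial e_a=\sum_bB_{ba}e_b$. By transversality, $B_{ba}=0$ unless $i_b\geq i_a-1$. We have
\[
\nabla_\partial\tilde e_a=t^{p-1}\sum_bp^{\,1+i_b-i_a}\,\phi(B_{ba})\,\tilde e_b,
\]
so $\wt{N}$ is $\nabla$-stable. Modulo $p$ only the terms with $i_b=i_a-1$ survive. Thus $\nabla_\partial=\partial+t^{p-1}T$ on $\wt{N}/p$, where $T$ is the matrix of $F^*(\ol{\theta}(\partial))$. This shows that the $U_i$ and the maps \eqref{graded} are horizontal.

The entries of $T$ are $p$-th powers, so the derivatives of $t^{p-1}T$ are scalar multiples of $T$ and commute with one another. Jacobson's formula gives
\[
(\partial+t^{p-1}T)^p=\partial^p+(t^{p-1}T)^p+\partial^{p-1}(t^{p-1})\,T=-T,
\]
since $\partial^p=0$, $T^3=0$ and $(p-1)!=-1$. Therefore $\psi(\partial)=-T$, which proves (2).
\end{proof}

\begin{lem}\label{key}
Let $N$ be as above, and let $M$ be another vector bundle with connection on $\mf{C}$. Assume that
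\begin{enumerate}
\item the Higgs bundle $(\ol{E},\ol{\theta})$ and the connection $\ol{M}$ have degree zero and are stable;
\item there is a horizontal isomorphism $M[1/p]\cong(F^*N)[1/p]$.
\end{enumerate}
Then $\ol{M}\cong\wt{N}/p$ as connections. In particular, the $p$-curvature of $\ol{M}$ vanishes if and only if $\ol{\theta}=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lattice}(1), $\wt{N}/p$ has degree $p\deg\ol{E}=0$. We first show that every horizontal coherent subsheaf $I\subset\wt{N}/p$ has $\deg I\leq0$. The sheaf $(I\cap U_i)/(I\cap U_{i-1})$ is a horizontal subsheaf of $F^*\ol{E}{}^i$. By Cartier descent it equals $F^*J^i$ for a subsheaf $J^i\subset\ol{E}{}^i$. Being horizontal, $I$ is preserved by the $p$-curvature. Lemma \ref{lattice}(2) and the faithful flatness of $F$ then show that $J=\bigoplus J^i$ is preserved by $\ol{\theta}$. Stability of $(\ol{E},\ol{\theta})$ gives $\deg I=p\deg J\leq0$.

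Since $\mf{C}$ is quasi-compact, we can multiply the isomorphism in (2) by a power of $p$ so that it maps $M$ into $\wt{N}$ but not into $p\wt{N}$. Its reduction is a non-zero horizontal map
\[
\beta\colon\ol{M}\to\wt{N}/p.
\]
If $\ker\beta$ were non-zero, it would have negative degree, by stability of $\ol{M}$. The image of $\beta$ would then be a horizontal subsheaf of positive degree, which we have excluded. So $\beta$ is an injection between vector bundles of the same rank and degree on a projective curve, and hence an isomorphism.
\end{proof}

\section{Shimura Varieties}\label{SVsection}

Let $(G,X)$ be a Shimura datum with $G$ adjoint and $\QQ$-simple. Then $G=\mr{Res}_{L/\QQ}G_0$ for a totally real field $L$ and an absolutely simple group $G_0$ over $L$ (\cite[2.3.4]{De79}). Let $\Sigma=\Hom(L,\RR)$, and let $\Sigma_c\subset\Sigma$ be the set of embeddings at which $G_0$ is compact. The axioms of a Shimura datum imply that
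\[
\Sigma_c\neq\Sigma.
\]
Fix a neat compact open subgroup $K\subset G(\mathbb{A}_f)$, put $\Gamma=G(\QQ)^+\cap K$, and let $S=\Gamma\backslash X^+$. This is a connected component of $\mr{Sh}_K(G,X)_{\CC}$.

The Lie algebra $\mf{g}$ of $G$ is an $L$-vector space, and $\mf{g}_{\CC}=\bigoplus_{\sigma\in\Sigma}\mf{g}_\sigma$ is its decomposition into simple ideals. The adjoint representation defines a polarizable variation of Hodge structure $\VV$ on $S$, with $\VV_{\CC}=\bigoplus\VV_\sigma$. The summand $\VV_\sigma$ is purely of type $(0,0)$ if and only if $\sigma\in\Sigma_c$. Let $\mc{V}_\sigma$ be the regular algebraic connection attached to $\VV_\sigma$, with its Hodge filtration. These filtered connections descend to a number field (\cite[Chapter III, \S\S 4--5]{Mi90}).

Let $k$ be a number field, Galois over $\QQ$, that contains the reflex field and all $\sigma(L)$, and over which the component $S$ of the canonical model and the $\mc{V}_\sigma$ are defined. We are free to enlarge $k$. The group $\Gal(k/\QQ)$ acts transitively on $\Sigma=\Hom(L,k)$. For a place $v\mid p$ of $k$ unramified over $\QQ$, let $\Fr_v\in\Gal(k/\QQ)$ be the arithmetic Frobenius at $v$. Let $\VV_p$ be the \'etale local system on $S_k$ attached to the representation $\mf{g}\otimes\QQ_p$; it carries an action of $L$.

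We recall the two theorems that we need about $\VV_p$.

\begin{thm}[Theorems 1.5 and 5.3.1 of \cite{DLLZ}]\label{dllz}
Let $v\mid p$ be a place of $k$, and let $\iota\colon\ol{\QQ}_p\xrightarrow{\sim}\CC$ be an isomorphism such that $\iota^{-1}|_k$ induces $v$. Let $V$ be an algebraic representation of $G$ over $\QQ_p$, and let $\mathbb{L}_V$ be the associated \'etale local system on $S_{k_v}$. Then $\mathbb{L}_V$ is de Rham. The algebraic connection $D_{\mr{dR}}(\mathbb{L}_V)\otimes_{k_v,\iota}\CC$ is isomorphic, functorially in $V$, to the regular connection on $S$ with monodromy $V\otimes_{\QQ_p,\iota}\CC$.
\end{thm}

\begin{thm}\label{crystalline}
After enlarging $k$, there are an integer $n$ and a smooth model $\mc{S}$ of $S_k$ over $\mc{O}_k[1/n]$ with the following property. For each place $v\mid p$ not dividing $n$, the local system $\VV_p$ is crystalline on the generic fiber of the $v$-adic completion of $\mc{S}$.
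\end{thm}

In real rank at least $2$, Theorem \ref{crystalline} is \cite[Theorem 7.1]{PST}, which rests on the appendix to that paper by Esnault and Groechenig. In real rank $1$ the datum is of abelian type, and the result is in \cite{Lo17}. The statement for all types is recorded in \cite[Theorem 1.1(3), Corollary 1.2]{Pa25}. We use only the following consequence of crystallinity (\cite{Fa89}, \cite[\S 3]{TT19}). There is a convergent $F$-isocrystal $D_{\mr{cris}}(\VV_p)$ on the special fiber at $v$, functorial in the local system, whose underlying connection is the restriction of $D_{\mr{dR}}(\VV_p)^{\mr{an}}$.

\begin{thm}\label{reciprocity}
Let $C$ be a smooth, projective, geometrically connected curve over $k$. Let $f\colon C\to S_k$ be a morphism such that the image of $\pi_1(C(\CC))\to\Gamma$ is Zariski-dense in $G$. Then for all but finitely many places $v$ of $k$, and for all $\sigma\in\Sigma$, the $p$-curvature of $f^*\mc{V}_\sigma$ at $v$ vanishes if and only if
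\[
\Fr_v^{-1}\circ\sigma\in\Sigma_c.
\]
\end{thm}

\begin{proof}
Put $M_\sigma=f^*\mc{V}_\sigma$, and shift its Hodge filtration so that the graded pieces lie in degrees $0,1,2$. Let $(E_\sigma,\theta_\sigma)$ be the associated Higgs bundle. Both $M_\sigma$ and $E_\sigma$ have degree zero. By Zariski-density, $f^*\VV_\sigma$ is irreducible. So $M_{\sigma,\CC}$ has no non-zero proper horizontal coherent subsheaf, and in particular it is stable. The Higgs bundle $(E_\sigma,\theta_\sigma)_{\CC}$ corresponds to $f^*\VV_\sigma$ under Simpson's correspondence, so it too is stable (\cite[Corollary 1.3 and \S 4]{Si92}). If $\theta_\sigma=0$, the Hodge filtration is horizontal, and by irreducibility it has a single jump. Since the type $(0,0)$ always occurs, we get
\begin{equation}\label{higgs}
\theta_\sigma=0\iff\sigma\in\Sigma_c.
\end{equation}

Enlarge $n$ so that it is even and divisible by the discriminant of $k$, and so that $C$, $f$ and the filtered connections $M_\sigma$ extend to a smooth projective curve $\mc{C}\to\mc{S}$ over $\mc{O}_k[1/n]$. By Lemma \ref{open}, we may also assume that all reductions of $M_\sigma$ and of $(E_\sigma,\theta_\sigma)$ are stable. Finally, we may assume that \eqref{higgs} holds on every closed fiber. Fix a place $v\mid p$ not dividing $n$.

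The field $L$ acts on $D=D_{\mr{dR}}(\VV_p|_{S_{k_v}})$. As $k$ splits $L$, we have $D=\bigoplus D_\sigma$, where $L$ acts on $D_\sigma$ through $\sigma\colon L\to k\subset k_v$. Choose $\iota$ as in Theorem \ref{dllz}. By functoriality the isomorphism in that theorem is $L$-linear, so
\[
D_\sigma\otimes_{k_v,\iota}\CC\cong\mc{V}_{\sigma,\CC}.
\]
Thus $f^*D_\sigma$ and $M_{\sigma,k_v}$ are geometrically irreducible connections that become isomorphic after an extension of the ground field. Horizontal homomorphisms commute with such extensions. Hence there is a non-zero horizontal map between them over $k_v$, and it is an isomorphism:
\begin{equation}\label{label}
f^*D_\sigma\cong M_{\sigma,k_v}.
\end{equation}

Let $\mc{D}$ be the pullback of $D_{\mr{cris}}(\VV_p)$ to the fiber of $\mc{C}$ at $v$. As a convergent isocrystal it decomposes in the same way, $\mc{D}=\bigoplus\mc{D}_\sigma$. Because $\mc{C}$ is proper, the generic fiber of its $v$-adic completion $\mf{C}$ is all of $C_{k_v}^{\mr{an}}$. By \eqref{label}, the connection on $\mf{C}$ underlying $\mc{D}_\sigma$ is $M_\sigma[1/p]$.

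The Frobenius structure $F^*\mc{D}\xrightarrow{\sim}\mc{D}$ commutes with $L$. The functor $F^*$ is semilinear for the Frobenius of $k_v$, which restricts to $\Fr_v$ on $k$. Hence, for $\tau\in\Sigma$, the field $L$ acts on $F^*\mc{D}_\tau$ through $\Fr_v\circ\tau$. Taking $\tau=\Fr_v^{-1}\circ\sigma$, we obtain $F^*\mc{D}_\tau\cong\mc{D}_\sigma$, that is,
\[
(F^*M_\tau)[1/p]\cong M_\sigma[1/p].
\]
Now apply Lemma \ref{key} with $N=M_\tau$ and $M=M_\sigma$. The $p$-curvature of $\ol{M}_\sigma$ vanishes if and only if $\ol{\theta}_\tau=0$. By \eqref{higgs} on the fiber at $v$, this holds if and only if $\tau\in\Sigma_c$.
\end{proof}

\begin{rmk}
If $\sigma\in\Sigma_c$, the theorem shows that the $p$-curvature of $f^*\mc{V}_\sigma$ vanishes at almost all places of degree one. These have density one, and yet the monodromy is infinite. So any proof of Theorem \ref{mainthm} has to use primes that do not split completely in $L$.
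\end{rmk}

\begin{cor}\label{nonvanishing}
Let $Y$ be a smooth connected complex variety, and let $f\colon Y\to S$ be a morphism such that the image of $\pi_1(Y)\to\Gamma$ is Zariski-dense in $G$. Then for no $\sigma\in\Sigma$ does $f^*\mc{V}_\sigma$ have vanishing $p$-curvatures.
\end{cor}

\begin{proof}
Suppose that $f^*\mc{V}_\sigma$ has vanishing $p$-curvatures. We first reduce to a projective curve. Replace $Y$ by an affine open subset, and then by a general linear section of dimension one. Neither step changes the image of $\pi_1(Y)$ (\cite[Part II, \S 5.1]{GM88}). The group $\Gamma\subset G_0(L)$ is torsion-free and acts faithfully on $\mf{g}_\sigma$. By Theorem \ref{katzlocal}, a small loop around any puncture of $Y$ therefore maps to $1\in\Gamma$. So on a punctured disc $f$ lifts to $X^+$. Realize $X^+$ as a bounded convex domain. The lift then extends holomorphically across the puncture. Its value there is its mean over a small circle, and so lies in $X^+$. Hence $f$ extends to the smooth completion $C$ of $Y$, and the extension is algebraic by GAGA. The $p$-curvature is $\mc{O}$-linear, so it still vanishes on $C$.

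Next we specialize. Extend $\mc{V}_\sigma$ to $\mc{S}$, enlarging $n$ if necessary. Choose a finitely generated $\mc{O}_k[1/n]$-algebra $R\subset\CC$ over which $C$ has a smooth projective model $\mc{C}_R$ and $f$ extends to $\mc{C}_R\to\mc{S}$. After localizing $R$, we may assume that it is smooth over $\mc{O}_k$, and that the $p$-curvature vanishes at every closed point of $\Spec R$. The inclusion $R\subset\CC$ is a point $t_0$ of the complex manifold $\Hom_{\mc{O}_k}(R,\CC)$. Choose a $\ol{\QQ}$-valued point $t$ in the same connected component. By Ehresmann's theorem, the fibers over $t$ and $t_0$ have conjugate monodromy groups in $\Gamma$. After enlarging $k$ and $n$, the point $t$ is a homomorphism $R\to\mc{O}_k[1/n]$. Its fiber is a pair $(C,f)$ as in Theorem \ref{reciprocity}, for which the $p$-curvature of $f^*\mc{V}_\sigma$ vanishes at all $v\nmid n$.

Choose $\tau\in\Sigma\setminus\Sigma_c$ and $g\in\Gal(k/\QQ)$ with $g\circ\tau=\sigma$. By the \v{C}ebotarev density theorem, infinitely many places $v$ of $k$ have $\Fr_v=g$. By Theorem \ref{reciprocity}, the $p$-curvature is non-zero at almost all of them. This is a contradiction.
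\end{proof}

It remains to pass from the definition of Shimura type to a morphism to a Shimura variety.

\begin{lem}\label{period}
Let $M$ be a connection of Shimura type on $Y$, and let $\mf{s}$ be a simple ideal of $\mf{h}^{\mr{ss}}$. After replacing $Y$ by a connected finite \'etale cover, there are $(G,X)$, $S$ and $\sigma$ as above, and a morphism $f\colon Y\to S$ with Zariski-dense monodromy, such that $\mf{s}\cong f^*\VV_\sigma$ as local systems.
\end{lem}

\begin{proof}
Pass to a cover on which $\mf{h}^{\mr{ss}}$ is a summand of $\WW\otimes\CC$. Let $W$ be the fiber of $\WW$ at a Hodge-generic point, $P$ its Mumford--Tate group, and $G'\subset\mr{GL}(W_{\QQ})$ the Zariski closure of the monodromy. After a further cover, $H$ and $G'$ are connected. Then $G'$ is a normal subgroup of $P^{\mr{der}}$ (\cite[\S 5, Theorem 1]{An92}), and $\mf{s}$ is a subrepresentation of $W_{\CC}$ under $G'_{\CC}$.

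The Zariski closure of the monodromy on $\mf{s}$ is the simple adjoint group $\Int(\mf{s})$. So we get a surjection $G'_{\CC}\to\Int(\mf{s})$. It factors through one $\QQ$-simple factor $G$ of $(G')^{\mr{ad}}$, and it identifies the representation $\mf{s}$ with a simple ideal of $\mf{g}_{\CC}$, where $\mf{g}=\Lie G$. By normality, $G$ is also a factor of $P^{\mr{ad}}$. Let $h\colon\mathbb{S}\to G_{\RR}$ be the projection of the homomorphism defining the Hodge structure on $W$, and let $X$ be its $G(\RR)$-conjugacy class. We check the three axioms for $(G,X)$.
\begin{itemize}
\item Every simple ideal $\mf{s}'$ of $\mf{g}_{\CC}$ is a Galois conjugate of $\mf{s}$, and so occurs in $W_{\CC}$. The evaluation map
\[
\mf{s}'\otimes\Hom_{G'}(\mf{s}',W_{\CC})\to W_{\CC}
\]
is injective and $P_{\CC}$-equivariant. The Hodge cocharacter has weights in $\{-1,0,1\}$ on $W_{\CC}$, so any two of its weights on $\mf{s}'$ differ by at most $2$. Its set of weights on $\mf{s}'$ is symmetric about $0$, and hence lies in $\{-1,0,1\}$.
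\item Since $W$ is polarizable, conjugation by $h(i)$ is a Cartan involution of $G_{\RR}$.
\item Regard $\mf{g}$ as an ideal of $\Lie G'\subset\End(W_{\QQ})$. The image $\Delta\subset G(\QQ)$ of $\pi_1(Y)$ preserves the lattice $\mf{g}\cap\End(W)$, so it is discrete in $G(\RR)$. It is Zariski-dense, hence infinite. Thus $G(\RR)$ is not compact, and $h$ is non-trivial.
\end{itemize}
As $\Delta$ preserves a lattice in $\mf{g}$, it has compact closure in $G(\mathbb{A}_f)$. After one more cover it therefore lies in $\Gamma=G(\QQ)^+\cap K$ for a neat $K$. The period map of the subvariation $\mf{g}\subset\End(\WW_{\QQ})$ is then a holomorphic map $f\colon Y\to\Gamma\backslash X^+$. It is algebraic by Borel's theorem (\cite[Theorem 3.10]{Bor72}), and by construction $\mf{s}\cong f^*\VV_\sigma$ for some $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may replace $Y$ by any connected finite \'etale cover, so we assume that $H$ is connected. Suppose that $\mf{h}^{\mr{ss}}$ has a simple ideal $\mf{s}$, and take $f$ and $\sigma$ as in Lemma \ref{period}. By Theorem \ref{katzlocal}, $M$ has regular singularities. The local system $\mf{s}$ is a subquotient of the local system of $\End(M)$. By the Riemann--Hilbert correspondence, $f^*\mc{V}_\sigma$ is therefore a subquotient of $\End(M)$, and so it has vanishing $p$-curvatures. This contradicts Corollary \ref{nonvanishing}. Hence $\mf{h}^{\mr{ss}}=0$, the group $H$ is solvable, and Theorem \ref{solvable} applies.
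\end{proof}

We finish with the application to locally symmetric varieties. The use of superrigidity here is that of \cite[\S 3]{FK09}.

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorems \ref{mainthm} and \ref{katzequiv}, it suffices to show that every flat connection $M$ on $Y$ is of Shimura type. Write $G=\prod G_i$ as a product of $\QQ$-simple groups, with simply connected covers $\wt{G}_i$. Pass to a finite \'etale cover of $Y$ such that $H$ is connected and the image of $\pi_1(Y)$ in $\Gamma$ is a product $\prod\Gamma_i$, where $\Gamma_i$ is the isomorphic image of an arithmetic subgroup of $\wt{G}_i(\QQ)$.

Let $\mf{s}$ be a simple ideal of $\mf{h}^{\mr{ss}}$, and consider the Zariski-dense homomorphism $\pi_1(Y)\to\Int(\mf{s})$. The closure of the image of a normal subgroup of $\pi_1(Y)$ is normal in $\Int(\mf{s})$, so it is trivial or everything. For the virtually solvable group $\ker(\pi_1(Y)\to\Gamma)$ it must be trivial. The homomorphism therefore factors through $\prod\Gamma_i$. The $\Gamma_i$ commute with one another, so exactly one of them has non-trivial image.

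By Margulis superrigidity (\cite[Chapter VIII, Theorem B(iii)]{Ma91}), the resulting homomorphism $\Gamma_i\to\Int(\mf{s})$ agrees on a subgroup of finite index with an algebraic homomorphism $\wt{G}_{i,\CC}\to\Int(\mf{s})$. This is surjective by Zariski-density. So on a finite cover of $Y$, the local system $\mf{s}$ is isomorphic to a simple ideal of $\Lie G_{i,\CC}$. There are finitely many $\mf{s}$. Hence on some finite cover $\mf{h}^{\mr{ss}}$ is a summand of $\WW\otimes\CC$, where $\WW$ is a sum of copies of the pullback of the variation on $S$ defined by a $\Gamma$-stable lattice in $\Lie G$.
\end{proof}

\end{document}
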